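# The Lieb–Solovej inequality on Kähler–Einstein flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coherent states maximize the integral of every convex function of the Husimi function on every Kähler–Einstein flag manifold. This covers all multiples of all fundamental weights of all compact simple Lie groups, and all compact Hermitian symmetric spaces. We prove the same for every irreducible representation of $SU(3)$, and we determine all cases of equality. For an arbitrary irreducible representation we prove the inequality after one explicit averaging of the convex function. The results extend to quasi-plurisubharmonic functions. They give sharp bounds for Toeplitz operators and for volumes of sublevel sets.

## 1. Introduction

Let $K$ be a compact, simply connected, semisimple Lie group with Haar probability measure $dk$. Let $V_\lambda$ be an irreducible representation with highest weight $\lambda\ne0$ and unit highest weight vector $v$. The *coherent projections* $|kv\rangle\langle kv|$ form a flag manifold $M$. The Berezin covariant symbol, or Husimi function, of a density matrix $\sigma$ is
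$$u_\sigma(k)=\langle kv,\sigma\,kv\rangle .$$
Put $u_0(k)=|\langle v,kv\rangle|^2$.

Karabegov [Ka] described the algebras of covariant and contravariant symbols on flag manifolds, and their semiclassical limits. We study a basic non-asymptotic question about this quantization: how concentrated can the symbol of a state be? The expected answer is that
$$\int_K F(u_\sigma)\,dk\le\int_K F(u_0)\,dk \tag{W}$$
for every continuous convex $F:[0,1]\to\mathbb R$.

### Previous results

The problem goes back to Wehrl [W] and Lieb [L]. Lieb and Solovej proved (W) for $SU(2)$ [LS1] and for the symmetric representations of $SU(n)$ [LS2], that is, for projective spaces. They conjectured it for a wide class of groups and representations. Equality for projective spaces is studied in [Fr, NRT, GO], and noncompact rank-one analogues in [Ku, Kl]. The extension to other representations of $SU(n)$, and to other compact groups, is posed as an open problem in [GO, §1.2].

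For general $(K,\lambda)$, Sugita [S] treated $F(u)=u^p$ with $p$ a positive integer. The strongest general result I know is that of H. Zhang [Z]. It covers $u^p$ $(p>1)$, $-u^p$ $(0<p<1)$ and $u\log u$. Those inequalities do not give the concentration bounds contained in (W).

Lieb and Solovej deduce (W) from a majorization theorem for quantum channels. Reuvers [R] showed that its general analogue is false, already for $SU(3)$.

### New results

Write $\lambda=\sum\ell_i\varpi_i$ in fundamental weights, and let $\rho$ be half the sum of the positive roots. The anticanonical bundle of $M$ has weight [Ka, Lemma 9]
$$\gamma=\sum_{\alpha>0,\ (\alpha,\lambda)>0}\alpha=\sum\gamma_i\varpi_i .$$
Here $\gamma_i>0$ if $\ell_i>0$, and $\gamma_i=0$ otherwise. Set
$$\kappa=\min_{\ell_i>0}\gamma_i/\ell_i,\qquad \tau=\max_{\ell_i>0}\gamma_i/\ell_i .$$
We call $\lambda$ *Einstein* if $\kappa=\tau$. This says that the invariant Kähler form $\omega_\lambda$ on $M$ is Einstein.

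**Theorem A.** *Suppose that on each simple factor of $K$, either*

1. *$\lambda$ is zero or Einstein, or*
2. *the factor is $SU(n)$ and $\lambda=a\varpi_j+b\varpi_{j+1}$ for some $j$.*

*Then (W) holds for every density matrix and every continuous convex $F$. If $F$ is not affine, equality holds only for coherent projections.*

Einstein weights include all multiples of a fundamental weight, of $\rho$, and of the highest root. So Theorem A applies to Slater determinants, to fermionic Gaussian states, to all compact Hermitian symmetric spaces, and to infinite families of representations of every exceptional group. Case 2 contains every irreducible representation of $SU(3)$.

For general $\lambda$, define a probability measure on $[0,\infty)$ by
$$\nu_\lambda=\frac\kappa\tau\,\delta_0+\Big(1-\frac\kappa\tau\Big)\kappa e^{-\kappa t}\,dt .$$
For a probability measure $\nu$ on $[0,\infty)$, put $F_\nu(u)=\int F(e^{-t}u)\,d\nu(t)$.

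**Theorem B.** *For every $K$ and $\lambda$, and every continuous convex $F$, (W) holds for $F_{\nu_\lambda}$, with the same cases of equality. In particular, (W) holds for every $F\in C^1[0,1]$ such that $F+uF'/\kappa$ is convex.*

Theorem B contains Zhang's theorem. It also covers, for example, $(u-t)_+^2$ for every $t\in[0,1]$. I do not prove (W) for arbitrary $F$ and arbitrary $\lambda$ at once: outside Theorem A, the averaging remains.

The proofs do not use integrality. For a real dominant weight $\lambda\neq 0$, put $w_0(k)=\sum\ell_i\log|\langle v_i,kv_i\rangle|^2$ and $u_0=e^{w_0}$, where $v_i$ is a unit highest weight vector of $V_{\varpi_i}$. We abbreviate plurisubharmonic to psh.

**Theorem C.** *Theorems A and B hold for real dominant $\lambda$, with $u_\sigma$ replaced by $e^w$, where $w$ is any $\omega_\lambda$-psh function with $\int e^w=\int u_0$. Such a $w$ is nonpositive. For non-affine $F$, equality holds only for the $K$-translates of $w_0$.*

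Taking $w=q\log|s|$ gives the corresponding inequality for holomorphic sections $s$ normalized in $L^q$, for any $q>0$. At the endpoint $q=\infty$ we can treat all weights of $SU(n)$.

**Theorem D.** *Suppose that $\lambda$ is Einstein, or that $K=SU(n)$ and $\lambda$ is arbitrary. Then for every $\omega_\lambda$-psh function $w$ and every $t>0$,*
$$\operatorname{vol}\{w\le\sup w-t\}\le\operatorname{vol}\{w_0\le-t\}.$$

All right-hand sides are explicit. For integral $\lambda$, Schur orthogonality and Weyl's formula give $\int u_0=\prod_{\alpha>0}(\rho,\alpha)/(\rho+\lambda,\alpha)$. As $\lambda$ varies, these are the joint moments of the bounded variables $|\langle v_i,kv_i\rangle|^2$. Hence, for every real dominant $\lambda$, the variable $-w_0$ is distributed as
$$\sum_{\alpha>0}\frac{(\lambda,\alpha)}{(\rho,\alpha)}\,\theta_\alpha ,$$
where the $\theta_\alpha$ are independent standard exponential variables.

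**Corollary.** *Under the hypotheses of Theorem A, let $\Omega\subset M$ satisfy $\operatorname{vol}\Omega=\operatorname{vol}\{u_0>t\}$ with $0<t<1$. Then*
$$\int_\Omega u_\sigma\le\int_{\{u_0>t\}}u_0 .$$
*Equality holds only if $\sigma$ is coherent and $\Omega=\{u_\sigma>t\}$ up to a null set. Moreover, the Toeplitz operator with a bounded real contravariant symbol $\varphi$ satisfies the sharp bound*
$$T_\varphi\le\dim V_\lambda\int_0^1\varphi^*u_0^*,$$
*where $*$ denotes decreasing rearrangement.*

*Proof.* Use $\int_\Omega u_\sigma\le t\operatorname{vol}\Omega+\int(u_\sigma-t)_+$ and Theorem A. Since $\operatorname{tr}(\sigma T_\varphi)=\dim V_\lambda\int\varphi u_\sigma$, the last claim follows by the layer-cake formula. ∎

### Method

As in [Z], which follows a strategy of Frank and Lieb [FL], we vary a maximizer along the complexified group and sum the second variations using the Casimir operator. For power functions, the first variation then gives the required sign.

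For general $F$, one must instead control the average of a complex moment map over a single level set of $u_\sigma$. This *level-set inequality* is the new ingredient. We derive it from Berndtsson's complex Prékopa theorem [B]. The device of passing from convexity and boundedness to monotonicity is borrowed from [BL]. The use of Hörmander's estimate in §5 is modeled on [C].

## 2. Potentials

Let $G$ be the complexification of $K$, let $B=TAN$ be the Borel subgroup, and write $M=G/P$. Let $\mathfrak p=i\mathfrak k$, and let $X\mapsto X^*$ be the conjugation of $\mathfrak g$ that fixes $\mathfrak p$. The Killing form $(\,,)$ is positive definite on $\mathfrak p$. We use it to identify weights with elements of $\mathfrak a\subset\mathfrak p$.

Fix an orthonormal basis $(X_j)$ of $\mathfrak p$. Choose root vectors with $(E_\alpha,E_\alpha^*)=1$, so that $[E_\alpha,E_\alpha^*]=\alpha$. Put
$$\phi_\lambda(g)=\sum\ell_i\log\|gv_i\|^2,\qquad W_0(g)=\sum\ell_i\log|\langle v_i,gv_i\rangle|^2 .$$

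A *potential of weight $\lambda$* is a psh function $W\not\equiv-\infty$ on $G$ such that
$$W(gb)=W(g)+\phi_\lambda(b)\qquad(b\in B).$$
The function $w=W-\phi_\lambda$ lives on $G/B$. It is psh, hence constant, on the compact fibres of $G/B\to M$. So $w$ lives on $M$, and the rule above holds for all $b\in P$.

The functions $w$ obtained in this way are exactly the $\omega_\lambda$-psh functions, where $\omega_\lambda=i\partial\bar\partial\phi_\lambda$. On $K$ we have $w=W$. A density matrix gives the potential $\log\langle gv,\sigma gv\rangle$, for which $e^w=u_\sigma$.

The group $G$ acts on potentials by $W_g=W(g\,\cdot)$. We call the potentials $(W_0)_k+c$, with $k\in K$ and $c\in\mathbb R$, *coherent*. They form a $G$-invariant set, because $G=B^-K$ and the opposite Borel subgroup $B^-$ changes $W_0$ only by constants.

### Standard tools

**Compactness.** The set $\{w:\sup w=0\}$ is compact in $L^1(M)$ [GZ].

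**Smoothing.** Averaging $W_g$ against an approximate identity on $G$ gives smooth potentials. The corresponding functions converge to $w$ in $L^1(M)$ and are uniformly bounded above.

**Berndtsson's theorem** ([B, Theorem 1.2], for the anticanonical bundle). *Consider a smooth family of volume forms on a Fano manifold, given in holomorphic coordinates by $e^{-\varphi(\xi,x)}|dx|^2$, with $\varphi$ jointly psh. Then minus the logarithm of the total volume is psh in $\xi$.*

The invariant volume form on $M$ has local weight $\phi_\gamma$. So the theorem has the following consequence.

> **(B)** Let $V(\xi,g)$ be smooth and jointly psh, and a potential of weight $\kappa\lambda$ in $g$. Then $-\log\int_Ke^{-V(\xi,k)}dk$ is psh in $\xi$.

Indeed, the relevant weight is $V+\phi_{\gamma-\kappa\lambda}$, and $\gamma-\kappa\lambda$ is dominant.

**The ray principle.** A smooth subharmonic function of $z$ that depends only on $t=\operatorname{Re}z$ is convex in $t$. If it is bounded above for $t\ge0$, it is therefore nonincreasing. The bound will usually come from
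$$W(e^{tY/2}k)\le\sup w+t(\lambda,Y)\qquad(t\ge0,\ Y\in\mathfrak a\text{ dominant}). \tag{1}$$
This holds because $\|e^{tY/2}kv_i\|^2\le e^{t(\varpi_i,Y)}$.

### The Casimir identity

Call $f\in C^\infty(\mathbb R)$ *tame* if $f$ and each of its derivatives is bounded on $(-\infty,0]$. For tame $f$, define on $G/K\times\mathbb R$
$$\mathcal I_f(g,c)=\int_Kf(W(gk)+c)\,dk .$$
A change of variables on $M$ writes this as $\int_Mf(w(x)+c+\beta(g,x))\,j(g,x)\,dx$, where $\beta$ and $j$ are smooth and independent of $W$. Thus $\mathcal I_f$ is smooth for every potential. By dominated convergence, its derivatives converge under smoothing of $W$. If $W$ is smooth, tameness is unnecessary.

Give $G/K$ the metric in which $t\mapsto ge^{tX/2}K$, for $X\in\mathfrak p$, is a geodesic of speed $|X|$. Let $o=eK$, and write
$$I(f)=\mathcal I_f(o,0)=\int f(w)\,dk,\qquad \Gamma(f)=\nabla_g\mathcal I_f(o,0)\in\mathfrak p .$$
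Replacing $W$ by $W_k$ replaces $\Gamma(f)$ by $\operatorname{Ad}(k^{-1})\Gamma(f)$.

For $X\in\mathfrak g$ and a smooth function $\varphi$ on $G$, let $\partial_X\varphi(g)$ and $\bar\partial_X\varphi(g)$ be the $z$- and $\bar z$-derivatives of $\varphi(e^{zX}g)$ at $z=0$. Then
$$\int_K\bar\partial_X\varphi\,dk=\int_K\partial_{X^*}\varphi\,dk. \tag{2}$$
For $X\in\mathfrak k$ this is the invariance of $dk$, and both sides are conjugate-linear in $X$.

For smooth $W$, define $\zeta:G\to\mathfrak g$ by $(\zeta,X)=\partial_XW$. By (2),
$$\Gamma(f)=\int_Kf'(w)\,\zeta\,dk. \tag{3}$$

**Lemma 1.** *For every potential,*
$$\Delta_g\mathcal I_f=|\lambda|^2\mathcal I_{f''}+2(\lambda,\rho)\mathcal I_{f'}.$$
*For smooth $W$, the value at $(o,0)$ equals $\sum_j\int\partial_{X_j}^2f(W)\,dk$.*

*Proof.* We may assume that $W$ is smooth and work at $(o,0)$. The second claim follows from (2).

The operator $\sum\partial_{X_j}^2$ is bi-invariant. In left-invariant holomorphic vector fields it is $\sum H_i^2+2\rho+2\sum_{\alpha>0}E_\alpha^*E_\alpha$, where $(H_i)$ is an orthonormal basis of $\mathfrak a$. These fields satisfy $E_\alpha f(W)=0$ and $Hf(W)=(\lambda,H)f'(W)$. This gives the first claim. ∎

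For $f(t)=e^{pt}$, this is the Casimir case of [Ka, Proposition 4].

**Lemma 2.** *Let $W$ be any potential, and put $m=\Gamma(\exp)/I(\exp)$.*

*(a) We have $e^{\sup w}\le\int e^w\big/\int u_0$.*

*(b) If $|m|=|\lambda|$, then $W$ is coherent.*

*Proof.* Almost every $k$ lies in $x(k)P$, with $x(k)$ in the unipotent radical of the parabolic subgroup opposite to $P$. Since $W_0(x(k))=0$, we have $W(gk)=W(gx(k))+w_0(k)$. Therefore
$$W(e^{t\lambda/2}k)-t|\lambda|^2=W\big(e^{t\lambda/2}x(k)e^{-t\lambda/2}\big)+w_0(k), \tag{4}$$
and the argument of $W$ on the right tends to $e$ as $t\to\infty$.

The probability measure $\pi=u_0\,dk/\int u_0$ is left $T$-invariant. Conjugating $x(k)$ by a regular antidominant cocharacter gives a holomorphic disc centred at $e$. The sub-mean value inequality on these discs gives $W(e)\le\int W(x(k))\,d\pi$. By Jensen's inequality,
$$e^{W(e)}\le\int e^{W(x(k))}d\pi=\frac{\int e^w}{\int u_0}. \tag{5}$$
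Equality forces $w-w_0$ to be constant. Applying (5) to each $W_k$ proves (a).

For (b), rotate $W$ so that $m$ is dominant. By (1), the ray principle applies to
$$\varphi(t)=\int\exp\big(W(e^{tm/2}k)-t(\lambda,m)\big)\,dk .$$
So $\varphi'(0)\le0$, that is, $|m|^2\le(\lambda,m)$. Since $|m|=|\lambda|$, we get $m=\lambda$ and $\varphi'(0)=0$. Being convex and nonincreasing, $\varphi$ is constant on $[0,\infty)$.

Now (4), upper semicontinuity and Fatou's lemma give $\int e^w\le e^{W(e)}\int u_0$. So equality holds in (5). ∎

## 3. The level-set inequality

Let $\nu$ be a probability measure on $[0,\infty)$. We say that $\lambda$ satisfies $(L_\nu)$ if
$$\Big|\int_K(\eta*\nu)(w)\,\zeta\,dk\Big|\le|\lambda|\int_K(\eta*\nu)(w)\,dk$$
for all smooth potentials and all nonnegative $\eta\in C_c^\infty(\mathbb R)$. For $\nu=\delta_0$, this says that the average of $\zeta$ over a level set of $w$ has length at most $|\lambda|$.

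By (3), truncation and smoothing, $(L_\nu)$ implies
$$|\Gamma(S*\nu)|\le|\lambda|\,I(S'*\nu) \tag{6}$$
for every potential and every tame nondecreasing $S$.

**Proposition 3.** *Every $\lambda$ satisfies $(L_{\nu_\lambda})$.*

*Proof.* Fix a smooth potential $W$ and a vector $a\in\mathfrak p$. Put
$$Q(f)=(|\lambda|^2+|a|^2)I(f')-2(a,\Gamma(f)).$$
Let $h=e^{-\chi}$, where $\chi$ is smooth and convex and $0<\chi'<\kappa$. We first show that
$$Q(-h'-\tau h)\ge0. \tag{7}$$
Set
$$Z=I(h),\qquad J=I(-h'),\qquad b=\Gamma(-h)/J .$$
Then $0<J\le\kappa Z$. Rotating $W$ and $a$ together, we may assume that $b$ is dominant.

*Step 1: a psh function.* The function $(r,s)\mapsto\kappa s+\chi(r-s)$ is convex and increasing in each variable. Hence
$$\kappa\phi_\lambda(g')+\chi\big(W(gg')+2\operatorname{Re}z-\phi_\lambda(g')\big)$$
is psh in $(g,z,g')$. It is a potential of weight $\kappa\lambda$ in $g'$. By (B),
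$$\Psi(g,z)=-\log\mathcal I_h(g,2\operatorname{Re}z)$$
is psh on $G\times\mathbb C$.

*Step 2: its gradient.* Let $Y$ be dominant. By (1), the ray principle applies to $\Psi(e^{zY/2},-z(\lambda,Y)/2)$. Its derivative at $0$ is $(J/Z)(b-\lambda,Y)$. Hence
$$(\lambda-b,Y)\ge0\qquad\text{for all dominant }Y. \tag{8}$$

*Step 3: its Levi form.* Let $\mathcal H(X)$ be the Levi form of $\Psi$ at $(e,0)$, evaluated on the vector $(X,-(a,X))$. It is a nonnegative Hermitian form on $\mathfrak g$. Differentiating along $z\mapsto(e^{zX},-z(a,X))$ and using (2), we find
$$
\begin{aligned}
Z\,\mathcal H(X)={}&-\int\partial_{X^*}\partial_Xh(W)\,dk+2\operatorname{Re}\big[\overline{(a,X)}\,(\Gamma(h'),X)\big]\\
&-|(a,X)|^2I(h'')+\frac{J^2}Z|(b-a,X)|^2 .
\end{aligned}
$$
We compute the trace of $\mathcal H$ in two orthonormal bases of $\mathfrak g$. In the basis $(X_j)$, Lemma 1 gives
$$Z\operatorname{tr}\mathcal H=Q(-h')+2(\lambda,\rho)J+\frac{J^2}Z|b-a|^2 .$$

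The vectors $a$, $b$ and $\Gamma(h')$ lie in $\mathfrak p$. So only the first term of $Z\mathcal H(X)$ changes when $X$ is replaced by $X^*$, and it changes by a commutator. Thus
$$Z\,|\mathcal H(E_\alpha)-\mathcal H(E_\alpha^*)|=|(\Gamma(h),\alpha)|=J(b,\alpha)\qquad(\alpha>0).$$
Since $\mathcal H\ge0$, the basis $\{H_i,E_\alpha,E_\alpha^*\}$ gives $Z\operatorname{tr}\mathcal H\ge2J(\rho,b)$.

Compare the two computations and use $J/Z\le\tau$. The result is
$$Q(-h')\ge-2J(\rho,\lambda-b)-\tau J|b-a|^2 .$$
By definition, $Q(-h)=J(|\lambda|^2-|b|^2+|b-a|^2)$. Therefore
$$
\begin{aligned}
J^{-1}Q(-h'-\tau h)&\ge\tau(|\lambda|^2-|b|^2)-2(\rho,\lambda-b)\\
&=(\lambda-b,\tau\lambda-\gamma)+\tau(\lambda-b,b)+(b,2\rho-\gamma).
\end{aligned}
$$
The equality holds because $2\rho-\gamma$ is a sum of positive roots orthogonal to $\lambda$. For the same reason the third term is nonnegative. The first two terms are nonnegative by (8), since $\tau\lambda-\gamma$ and $b$ are dominant. This proves (7).

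*Step 4: localization.* Take $\chi_\varepsilon(t)=\kappa\varepsilon\log(1+e^{t/\varepsilon})$. Then $h_\varepsilon=e^{-\chi_\varepsilon}$ converges uniformly to $h_0(t)=e^{-\kappa t_+}$. As distributions,
$$-h_0''-\tau h_0'=\tau\nu_\lambda .$$
Apply (7) to the translates of $h_\varepsilon$, integrate against $\eta$, and let $\varepsilon\to0$. By (3),
$$\int(\eta*\nu_\lambda)(w)\,\big(|\lambda|^2+|a|^2-2(a,\zeta)\big)\,dk\ge0 .$$
Finally, choose $a$ of length $|\lambda|$ in the direction of $\int(\eta*\nu_\lambda)(w)\zeta\,dk$. ∎

## 4. From the level-set inequality to majorization

**Proposition 4.** *Suppose that $\lambda$ satisfies $(L_\nu)$ and that $\nu(\{0\})>0$. Let $W$ be a potential with $\int e^w=\int u_0$. Then for every continuous convex $F$ on $[0,1]$,*
$$\int F_\nu(e^w)\,dk\le\int F_\nu(u_0)\,dk .$$
*The inequality is strict unless $F$ is affine or $W$ is coherent.*

*Proof.* Let $\mathcal X$ be the set of potentials normalized in this way. It is compact in $L^1(M)$, and $w\le0$ on it by Lemma 2(a). Each $g\in G$ acts continuously on $\mathcal X$ by
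$$W\mapsto W_g-\psi(g),\qquad \psi(g)=\log\frac{\mathcal I_{\exp}(g,0)}{\int u_0}.$$

First let $F$ be smooth on $\mathbb R$ with $F''>0$. Put $f(t)=F_\nu(e^t)$ and $\eta(t)=e^{2t}F''(e^t)$. Then $f'-f=S*\nu$, where $S$ is tame and $S'=\eta$. For $W\in\mathcal X$, define on $G/K$
$$\Phi(g)=\mathcal I_f(g,-\psi(g)),\qquad \mathcal E=\Delta+2\nabla\psi\cdot\nabla .$$
At $o$ we have $\nabla\psi=m$. Lemma 1 and the chain rule give
$$
\begin{aligned}
\Delta\psi&=|\lambda|^2+2(\lambda,\rho)-|m|^2,\\
\nabla\Phi&=\Gamma(f)-I(f')\,m,\\
\Delta\Phi&=(|\lambda|^2+|m|^2)I(f'')-2(m,\Gamma(f'))-(|\lambda|^2-|m|^2)I(f').
\end{aligned}
$$
Combining these with (6), we obtain
$$
\begin{aligned}
\mathcal E\Phi(o)&=(|\lambda|^2+|m|^2)I(f''-f')-2(m,\Gamma(f'-f))\\
&\ge(|\lambda|-|m|)^2\,I(\eta*\nu).
\end{aligned} \tag{9}
$$
The same holds at every point $g$, with $m$ and $I$ computed for $W_g-\psi(g)$.

Let $\mathcal Y\subset\mathcal X$ be nonempty, closed and $G$-invariant. Let $W$ maximize the continuous functional $I(f)$ on $\mathcal Y$. Then $\Phi$ has a maximum at $o$, so $\mathcal E\Phi(o)\le0$. Since $\eta>0$, (9) forces $|m|=|\lambda|$. By Lemma 2(b), $W$ is coherent.

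Taking $\mathcal Y=\mathcal X$ proves the inequality for such $F$, and then for all $F$ by uniform approximation. We have also shown that *every orbit closure in $\mathcal X$ contains a coherent potential.*

*Strictness.* We need a lower bound for $I(\eta)$. Given $t_1<t_2$, put
$$p(w)=\min\big(\operatorname{vol}\{w<t_1\},\ \operatorname{vol}\{w>t_2\}\big).$$
This quantity is lower semicontinuous on $L^1$. We claim that there is $c=c(K,\lambda)>0$ such that
$$I(\eta)\ge c\,p(w)^2\int_{t_1}^{t_2}\eta \tag{10}$$
for all potentials and all continuous $\eta\ge0$.

To see this, we may assume that $w$ is smooth and that $\eta\in C_c^\infty(t_1,t_2)$ has integral $1$. Let $S$ be the primitive of $\eta$ with $0\le S\le1$. Since $\Delta_Mw\ge-C$,
$$\int\eta(w)|\nabla w|^2=-\int S(w)\,\Delta_Mw\le C .$$
The $L^1$ Poincaré inequality on $M$ and Cauchy–Schwarz then give
$$p(w)\le\int|S(w)-I(S)|\le C'\int\eta(w)|\nabla w|\le C''I(\eta)^{1/2},$$
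which is (10).

Now suppose that $F$ is not affine and that $W\in\mathcal X$ is not coherent. Choose $t_1<t_2<0$ such that $F$ is differentiable at $e^{t_1}$ and $e^{t_2}$, with different derivatives. Approximate $F$ uniformly on $[0,1]$ by smooth $F_j$ with $F_j''>0$. Their derivatives converge at these two points, so $\int_{t_1}^{t_2}\eta_j$ is bounded below by a positive constant for large $j$.

We have $p(w_0)>0$, and the orbit of $W$ accumulates at a coherent potential. So $p$ has a positive lower bound on some open subset of $G/K$. No translate of $W$ is coherent, so $|m|\ne|\lambda|$ everywhere.

By (9), (10) and $\eta_j*\nu\ge\nu(\{0\})\eta_j$, there is a nonzero function $\theta\ge0$ in $C_c^\infty(G/K)$ with $\mathcal E\Phi_j\ge\theta$ for all large $j$. Take a ball containing $o$ and the support of $\theta$. Solve $\mathcal E\beta=\theta$ there with zero boundary values. The strong maximum principle gives $\beta(o)<0$. The maximum principle for $\Phi_j-\beta$, together with the inequality already proved, gives
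$$\Phi_j(o)\le\int(F_j)_\nu(u_0)\,dk+\beta(o).$$
Let $j\to\infty$. ∎

## 5. The unitary groups

In this section we work on $GL_n$ with the trace form. A potential of weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ satisfies
$$W(gb)=W(g)+\sum_c\lambda_c\log|b_{cc}|^2$$
for upper triangular $b$. Potentials on $SL_n$ extend to $GL_n$ by homogeneity. Adding $s\log|\det|^2$ to $W$ leaves $w$ unchanged and shifts $\lambda$ and $\zeta$ by the scalar $s$. Also $\operatorname{tr}\zeta=\sum\lambda_c$.

We use the following criterion twice. A smooth function is psh if, at each point, it is touched from below by a local smooth psh function.

The first step extends Berndtsson's theorem to weights for which the curvature need not be nonnegative.

**Lemma 5.** *Let $\mu$ be dominant with $\mu_1-\mu_n\le n$. Let $V(\xi,g)$ be smooth and jointly psh, and a potential of weight $\mu$ in $g\in GL_n$. Then $-\log\int_{U(n)}e^{-V(\xi,k)}dk$ is psh in $\xi$.*

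*Proof.* We use induction on $n$. The case $n=1$ is trivial. Normalize $\mu_n=0$, and let $r\ge1$ be the least index with $\mu_{r+1}\le n-r$. Then $\mu_1-\mu_r\le r$. So both $(\mu_1,\dots,\mu_r)$ and $(\mu_{r+1},\dots,\mu_n)$ satisfy the hypothesis of the lemma.

Put $L=U(r)\times U(n-r)$. By two applications of the inductive hypothesis,
$$\Psi(\xi,g)=-\log\int_Le^{-V(\xi,gl)}dl$$
is psh. It is right invariant under $L$ and under the block matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$.

We claim that, for invertible contractions $A_1$ and $A_2$,
$$\Psi\big(\xi,g\operatorname{diag}(A_1^{-1},A_2)\big)+n\log|\det A_1|^2\le\Psi(\xi,g). \tag{11}$$
For $l\in L$, write $\operatorname{diag}(A_1^{-1},A_2)\,l=l'b$ with $l'\in L$ and $b$ upper triangular. Then $|b_{cc}|\ge1$ for $c\le r$, and $|b_{cc}|\le1$ for $c>r$. Since $0\le\mu_c\le n$, the left side of (11) is at most $\max_{l'\in L}V(\xi,gl')$. By polar decomposition we may assume $A_i=e^{-Y_i}$ with $Y_i\ge0$. The ray principle along $A_i=e^{-zY_i}$ then proves (11).

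For an $n\times r$ matrix $S$ of rank $r$, choose a unitary matrix $U=(U_1,U_2)$ such that $U_1$ has the same range as $S$. Put
$$\Theta(\xi,S)=\Psi(\xi,U)+n\log\det S^*S .$$
Fix $S_0$ and a corresponding unitary matrix $(C_1,C_2)$. For $S$ near $S_0$, the matrix
$$g(S)=\big(S(C_1^*S)^{-1},\,C_2\big)=U\begin{pmatrix}(C_1^*U_1)^{-1}&*\\0&U_2^*C_2\end{pmatrix}$$
depends holomorphically on $S$. By (11),
$$\Psi(\xi,g(S))+n\log|\det C_1^*S|^2\le\Theta(\xi,S),$$
with equality at $S=S_0$. Hence $\Theta$ is psh.

The invariant volume form of the Grassmannian has local weight $n\log\det S^*S$. So $e^{-\Theta}$ is a family of volume forms on the Grassmannian, with total volume proportional to $\int_{U(n)}e^{-V}$. Berndtsson's theorem finishes the proof. ∎

**Proposition 6.** *Let $W$ be a smooth potential on $GL_n$, of any weight, and let $\eta\ge0$ be continuous. Then, as Hermitian matrices,*
$$\lambda_n\int\eta(w)\,dk\ \le\ \int\eta(w)\,\zeta\,dk\ \le\ \lambda_1\int\eta(w)\,dk .$$

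*Proof.* Let $\Pi$ be the order-reversing permutation matrix. The potential $W((g^T)^{-1}\Pi)$ has weight $(-\lambda_n,\dots,-\lambda_1)$, and passing to it replaces the middle integral by minus its transpose. So it suffices to prove the lower bound. Normalize $\lambda_n=0$.

*Step 1: reduction to the first column.* Let $z_1,\dots,z_n$ be the columns of $k$. Let $\partial_{c,y}$ be the holomorphic derivative of column $c$ in the direction $y\in\mathbb C^n$. Then
$$y^*\zeta y=\sum_c(y^*z_c)\,\partial_{c,y}W .$$
We show that each term has nonnegative integral against $\eta(w)$.

For the term with index $c$, condition on $z_1,\dots,z_{c-1}$. By the right $N$-invariance of $W$, we may replace $y$ by its projection onto their orthogonal complement. The term then becomes the first term for a potential on $GL_{n-c+1}$ of weight $(\lambda_c,\dots,\lambda_n)$.

So we may take $c=1$ and $|y|=1$. If $\lambda_1=0$, then $W$ is constant and there is nothing to prove. Otherwise rescale $W$ so that $\lambda_1=n-1$.

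*Step 2: integration by parts.* Put $q=|y^*z_1|^2$. Let $R_{cd}$ be the left-invariant holomorphic vector field of the matrix unit $E_{cd}$. On $U(n)$ we have $\partial_{1,y}=\sum_d(z_d^*y)R_{d1}$. Also $R_{11}W=\lambda_1$, and $\bar R_{1d}W=0$ for $d>1$.

As in (2), $\int R_{d1}\varphi=\int\bar R_{1d}\varphi$. Taking $\varphi=(y^*z_1)(z_d^*y)f(W)$ with $d>1$ gives
$$\int(y^*z_1)(z_d^*y)\,R_{d1}f(W)\,dk=\int\big(q-|y^*z_d|^2\big)f(w)\,dk .$$
Summing over $d$, we get for every smooth $f$
$$\int f'(w)(y^*z_1)\,\partial_{1,y}W\,dk=\int\big[(n-1)q\,f'(w)+(nq-1)f(w)\big]dk. \tag{12}$$

*Step 3: integration over the other columns.* Let $h=e^{-\chi}$, where $\chi$ is smooth and convex and $0<\chi'<1$. Put $\lambda'=(\lambda_2,\dots,\lambda_n)$ and
$$\Psi(g,s)=-\log\int_{U(n-1)}e^{-s}\,h\big(W(g\operatorname{diag}(1,l))-s\big)\,dl .$$
Regard $s$ as the real part of a complex variable. Since $\lambda_2-\lambda_n\le n-1$, Lemma 5 applies to the following function of $A\in GL_{n-1}$:
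$$\phi_{\lambda'}(A)+s+\chi\big(W(g\operatorname{diag}(1,A))-s-\phi_{\lambda'}(A)\big).$$
Hence $\Psi$ is psh. Since $\lambda'\ge0$, the argument for (11) gives $\Psi(g\operatorname{diag}(1,A),s)\le\Psi(g,s)$ for invertible contractions $A$.

For $z\in\mathbb C^n\setminus\{0\}$, define $\Theta(z,s)=\Psi((z,C_z),s)$, where the columns of $C_z$ form an orthonormal basis of $z^\perp$. Fix $z_0$. For $z$ near $z_0$,
$$\Psi((z,C_{z_0}),s)=\Psi\big((z,C_z)\operatorname{diag}(1,C_z^*C_{z_0}),s\big)\le\Theta(z,s),$$
with equality at $z_0$. Thus $\Theta$ is psh. Also $\partial_s\Theta>0$, because $\chi'<1$.

*Step 4: Hörmander's estimate.* The function
$$\Theta_\epsilon(z)=\Theta\big(z,(n-1)\log|z+\epsilon y|^2\big)$$
is jointly psh near $\epsilon=0$. It satisfies
$$\Theta_{t\epsilon}(tz)=\Theta_\epsilon(z)+(n-1)\log|t|^2\qquad(t\in\mathbb C^*).$$
So $\Theta_0$ is a metric on $\mathcal O(n-1)\to\mathbb P^{n-1}$. Its curvature is strictly positive, since $\partial_s\Theta>0$.

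The derivative $\dot\Theta=\partial_\epsilon\Theta_\epsilon|_{\epsilon=0}$ is homogeneous of degree $-1$. It is therefore a smooth section of $K_{\mathbb P^{n-1}}\otimes\mathcal O(n-1)=\mathcal O(-1)$. This bundle has no nonzero holomorphic sections, so $\dot\Theta$ is the only solution of its own $\bar\partial$-equation. Hörmander's estimate [D, Chapter VIII] gives the first inequality in
$$\int|\dot\Theta|^2e^{-\Theta_0}\le\int|\bar\partial\dot\Theta|^2_{i\partial\bar\partial\Theta_0}\,e^{-\Theta_0}\le\int\big(\partial_\epsilon\partial_{\bar\epsilon}\Theta_\epsilon\big)\big|_{\epsilon=0}\,e^{-\Theta_0}.$$
The second holds pointwise, by joint plurisubharmonicity.

The two outer integrands are homogeneous of degree $-2n$, so their integrals may be taken over the unit sphere. The inequality then says that
$$\partial_\epsilon\partial_{\bar\epsilon}\Big|_{\epsilon=0}\int_{U(n)}e^{-s_\epsilon}h(w-s_\epsilon)\,dk\le0,\qquad s_\epsilon=(n-1)\log|z_1+\epsilon y|^2 .$$
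At $\epsilon=0$ we have $|\partial_\epsilon s_\epsilon|^2=(n-1)^2q$ and $\partial_\epsilon\partial_{\bar\epsilon}s_\epsilon=(n-1)(1-q)$. Differentiating and dividing by $n-1$, we obtain
$$\int\big[(n-1)q\,(h'+h'')(w)+(nq-1)(h+h')(w)\big]dk\le0 .$$
So (12) is nonnegative for $f=-h-h'$.

Finally, localize as in Step 4 of Proposition 3, with $\kappa=\tau=1$. Since $-h_0'-h_0''=\delta_0$, we obtain $\int\eta(w)(y^*z_1)\partial_{1,y}W\,dk\ge0$. ∎

## 6. Proofs of the theorems

**Theorems A, B and C.** By Proposition 3, every Einstein weight satisfies $(L_{\delta_0})$.

Next let $\lambda=a\varpi_j+b\varpi_{j+1}$ for $SU(n)$. At most one entry of $\lambda$ lies strictly between $\lambda_n$ and $\lambda_1$. So the vertices of the polytope
$$\Big\{x\in[\lambda_n,\lambda_1]^n:\ \sum x_c=\sum\lambda_c\Big\}$$
are the permutations of $\lambda$. By Proposition 6, the spectrum of $\int\eta(w)\zeta\big/\int\eta(w)$ lies in this polytope. Taking $\lambda$ traceless, we conclude that this matrix has norm at most $|\lambda|$. Thus $(L_{\delta_0})$ holds.

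The property $(L_{\delta_0})$ passes to products. Indeed, $\zeta=(\zeta_1,\zeta_2)$, and the restriction of a smooth potential to either factor is a potential. So by Fubini's theorem, the average of $\zeta_i$ has length at most $|\lambda_i|$.

Proposition 4 with $\nu=\delta_0$ now gives Theorem A. With $\nu=\nu_\lambda$ it gives the first part of Theorem B. Both hold in the generality of Theorem C. For the equality cases with density matrices, recall that an operator is determined by its covariant symbol.

For the last part of Theorem B, let $F_1=F+uF'/\kappa$ be convex. Then $F(u)=\int_0^\infty F_1(e^{-t}u)\,\kappa e^{-\kappa t}dt$. The Laplace transform of $\nu_\lambda$ is
$$\frac{\kappa(p+\tau)}{\tau(p+\kappa)},$$
so $\kappa e^{-\kappa t}dt=\nu_\lambda*(\tau e^{-\tau t}dt)$. Hence $F=(F_2)_{\nu_\lambda}$, where $F_2(u)=\int_0^\infty F_1(e^{-t}u)\,\tau e^{-\tau t}dt$ is convex. ∎

**Theorem D.** By smoothing and translation, it suffices to prove
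$$\int f(w)\,dk\ge\int f(W(e)+w_0)\,dk \tag{13}$$
for smooth potentials $W$ and bounded, smooth, nondecreasing $f$.

Suppose that $\lambda$ is Einstein. Apply $(L_{\delta_0})$ to the translates of $W$. It shows that $\int f\big(W(e^{t\lambda/2}k)-t|\lambda|^2\big)dk$ is nonincreasing in $t$. By (4), its limit as $t\to\infty$ is the right side of (13).

For $GL_n$ we use induction on $n$, the case $n=1$ being trivial. Normalize $\lambda_n=0$, and put $g_t=\operatorname{diag}(1,\dots,1,e^{-t})$. By Proposition 6, $\int f(W(g_tk))\,dk$ is nonincreasing in $t$.

Let $k'$ be the upper left $(n-1)\times(n-1)$ block of $k$, and put $W'(A)=W(\operatorname{diag}(A,1))$. Since $\lambda_n=0$, the potential $W$ does not depend on the last column. So $W(g_tk)\to W'(k')$ for almost every $k$.

Write $k'=lb$, with $l$ unitary and $b$ upper triangular with positive diagonal. By left invariance, $l$ is Haar distributed and independent of $b$. Put $R=\sum_{c<n}\lambda_c\log b_{cc}^2$. Then
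$$W'(k')=W'(l)+R,\qquad w_0(k)=W_0'(l)+R .$$
The inductive hypothesis, applied conditionally on $b$, gives (13). ∎
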